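\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{examples}[equation]{Examples}

\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\AQ}{\operatorname{D}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ex}{\operatorname{Ex}}

\begin{document}
\title{A realization theorem for bounded cotangent complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be an elliptic differential graded algebra over $\CC$. Our main result says that $C$ becomes the Koszul complex of an ideal in a noetherian local ring after tensoring with an artinian ring and with an exterior algebra on classes of degree one. It follows that the cotangent complex of every elliptic algebra is realized by a surjection of ordinary rings, and that the Betti numbers of a bounded cotangent complex can be prescribed arbitrarily in any finite range of degrees above two. As an application, we realize the homology of the orbit spaces of partition complexes as Andr\'e--Quillen homology of noetherian rings.
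\end{abstract}
\maketitle

\section{Introduction}

Write $|\Pi_d|$ for the partition complex of a set with $d$ elements, and $|\Pi_d|^\diamond$ for its unreduced suspension. By Arone's branching rule~\cite{arone}, the quotient of a partition complex by a proper Young subgroup is a wedge of spaces of the form
\[
Z(l,d)={}_{\Sigma_d}\backslash\left(S^{ld-1}\wedge|\Pi_d|^\diamond\right),
\]
where $Z(l,1)=S^{l-2}$ by convention. These spaces are rationally trivial, except when $d=1$, or when $d=2$ and $l$ is even~\cite[Proposition 1.12]{arone}. Arone and Brantner~\cite{AB} found that their homology is the Andr\'e--Quillen homology of the trivial square-zero extension $k\oplus k[l]$. So in characteristic zero these derived rings have cotangent complexes that are bounded, but reach higher and higher degrees as $l$ grows.

In this paper we ask how much of this behavior occurs among ordinary rings. The algebras $\CC\oplus\CC[l]$, for $l\ge2$, are the simplest members of a class familiar from rational homotopy theory. We call a graded-commutative differential graded algebra \emph{elliptic} if its homology is finite-dimensional and it has a minimal model $\CC[Y]$ in which $Y$ is a finite-dimensional graded vector space concentrated in degrees $\ge 2$. Our grading is homological. For a ring homomorphism $R\to S$ and an $S$-module $M$, let $\AQ_i(S|R;M)=\HH_i(L_{S/R}\otimes_S M)$ be the Andr\'e--Quillen homology. Our answer is that every elliptic algebra occurs.

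\begin{theorem}\label{theorem: main}
Let $C=\CC[Y]$ be an elliptic algebra whose top homology is in degree $h$. Let $b$ be sufficiently large, and put $n=h+b$. There are a local ring $R$, essentially of finite type over $\CC$, and elements $t_1,\dots,t_n$ of its maximal ideal with the following properties. The ring $S=R/(t_1,\dots,t_n)$ is a trivial square-zero extension $\CC\oplus\CC^N$, and there is an equivalence of commutative differential graded algebras
\begin{equation}\label{equation: main}
K(t_1,\dots,t_n;R)\simeq S\otimes\Lambda(e_1,\dots,e_b)\otimes C.
\end{equation}
Consequently, for every $S$-module $M$ and every $i\ge 3$,
\begin{equation}\label{equation: AQ}
\AQ_i(S|R;M)\cong M\otimes_\CC Y_{i-1}.
\end{equation}
\end{theorem}

On the left of~\eqref{equation: main} is the Koszul complex. On the right, $S$ sits in degree zero and the $e_i$ are cycles of degree one. The exterior factor affects the cotangent complex only in degree two, which is why it is absent from~\eqref{equation: AQ}.

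\begin{examples}
Take $C=\CC\oplus\CC[3]$. Then $\AQ_4(S|R;M)\cong M$, and all other groups above degree two vanish. For $C=\CC\oplus\CC[2]$ the non-zero groups above degree two are $\AQ_3$ and $\AQ_6$. They correspond to $Z(2,1)=S^0$ and $Z(2,2)=\Sigma^2\mathbb RP^1$.

More generally, let $f_1,\dots,f_s$ be decomposable homogeneous polynomials in variables $z_1,\dots,z_r$ of positive even degrees, and suppose that they generate an ideal of finite codimension. The Koszul complex on the $f_j$ is elliptic. The theorem gives a surjection whose Andr\'e--Quillen homology above degree two has one generator in degree $|z_i|+1$ for each $i$, and one in degree $|f_j|+2$ for each $j$.
\end{examples}

Quillen conjectured that if $R\to S$ is a homomorphism of finite type between noetherian rings and $\AQ_i(S|R;-)=0$ for $i\gg0$, then $\AQ_i(S|R;-)=0$ for all $i\ge3$~\cite[5.6]{quillen}. Avramov proved this when $S$ has finite flat dimension over $R$~\cite{avramov}, following work of Avramov and Halperin in characteristic zero~\cite{AH}. Under the same hypothesis, Briggs and Iyengar showed that the vanishing of a single functor $\AQ_i$ with $i\ge2$ is enough~\cite{BI}. Avramov and Iyengar proved the conjecture for algebra retracts~\cite{AI}, and Sch\"urg recently proved it in positive residue characteristic~\cite{schurg}.

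Any $C\ne\CC$ in Theorem~\ref{theorem: main} shows that the conjecture fails in characteristic zero. The freedom to choose $C$ says much more. We prove the following in Section~\ref{section: betti}.

\begin{corollary}\label{corollary: betti}
Let $\beta_3,\dots,\beta_m$ be any non-negative integers. There is a surjection $R\to S$ of noetherian local $\CC$-algebras with residue field $\CC$ such that $\dim\AQ_i(S|R;\CC)=\beta_i$ for $3\le i\le m$, and $\AQ_i(S|R;-)=0$ for $i>2m$.
\end{corollary}

The equivalence~\eqref{equation: main} can be reduced modulo almost every prime. The torsion in the homology of the spaces $Z(l,d)$ then becomes visible as well. This is the subject of Section~\ref{section: orbits}.

\begin{corollary}\label{corollary: orbits}
Let $l\ge 2$. For all but finitely many primes $p$ there is a surjection $R\to S$ of noetherian local rings with residue field $k=\overline{\mathbb F}_p$ such that, for all $i\ge3$,
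\[
\AQ_i(S|R;k)\cong\bigoplus_{d\ge1}\widetilde\HH_{i-3}(Z(l,d);k).
\]
The same holds with $k=\CC$.
\end{corollary}

For $C=\CC$, the ideals in Theorem~\ref{theorem: main} are quasi-complete intersections, a class studied in~\cite{BMR, AHS}. Our proof builds a derived object first and then removes its higher homology. For modules, this strategy was used by Roberts and Srinivas~\cite{RS}, and perfect complexes are also the starting point of Ma's recent counterexamples to conjectures of Peskine and Szpiro~\cite{ma}. Here we have to keep a commutative multiplication, and control a derived fibre exactly. We do not claim that $R$ can be taken to be artinian, nor that every bounded cotangent complex comes from an elliptic algebra.

The idea is as follows. Put $F=\Lambda(e_1,\dots,e_b)\otimes C$. We need a deformation of $S\otimes F$ over $\mathbb A^n$ whose total space has no higher homology. Adding a generator to $S$ adds a free $F$-module to the fibre. We deform that module so that it provides one cell, which can be used to kill homology, together with an error term supported on a hyperplane. Each cell thus creates a new error. But if the hyperplanes are in general position, then fewer than $n$ of them pass through any point other than the origin. By Forster's theorem on numbers of generators, the number of cells needed to remove \emph{all} the errors is then independent of the number of errors.

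\subsubsection*{Organization of the paper}
Section~\ref{section: prelim} collects facts about square-zero extensions and perfect complexes. In Section~\ref{section: towers} we bound the number of cells needed to make an algebra flat. In Section~\ref{section: splitting} we use ellipticity to construct a first deformation, and in Section~\ref{section: cells} we construct the cells and bound their errors. Section~\ref{section: proof} contains the proof of the main theorem. The two corollaries are proved in Sections~\ref{section: betti} and~\ref{section: orbits}.

\section{Preliminaries}\label{section: prelim}

Until Section~\ref{section: orbits}, $k$ is a field of characteristic zero. An \emph{algebra} is a non-negatively graded commutative differential graded algebra, considered up to quasi-isomorphism. Tensor products and pullbacks are derived. An object is \emph{discrete} if its homology lies in degree zero.

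Let $\OO=k[t_1,\dots,t_n]$ and $U=\mathbb A^n\setminus\{0\}$. For an $\OO$-module or $\OO$-algebra $X$, put $X_0=X\otimes_\OO k$. This is the fibre of $X$ at the origin. We write $X_W$ for the restriction to a principal open set $W$. The \emph{amplitude} of $X$ is its Tor-amplitude over $\OO$.

Unless we say otherwise, our $\OO$-algebras are augmented, and perfect as $\OO$-modules. They act on $\OO$-modules through the augmentation. The same conventions apply over $\OO_W$ and over $k$. If $X$ and $X'$ are modules over such an algebra $D$, both perfect over $\OO$, then the formation of $\Hom_D(X,X')$ in the derived category commutes with localization of $\OO$. Indeed, $X$ has a semifree resolution with finitely many generators in each degree, and $X'$ is bounded. The same is true with $L_{D/\OO}$ in place of $X$.

\subsection{Square-zero extensions}
For a connective $D$-module $M$, let
\[
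\Ex(D;M)=\Hom_D(L_{D/\OO},M[1]).
\]
A class $\theta$ in this group determines a square-zero extension $D^\theta\to D$ with fibre $M$. The zero class gives the trivial extension $D\ltimes M$. We use the following standard facts; see~\cite[Section 7.4.1]{lurie}.
\begin{enumerate}
\item The construction commutes with base change in $\OO$ and with pullback along maps $D'\to D$. Multiplying $\theta$ by a unit of the base ring gives an equivalent algebra over $D$.
\item If $M$ is an iterated extension of connective modules $M_i$, then $D^\theta\to D$ is a composite of square-zero extensions by the $M_i$.
\item A surjection of differential graded algebras whose kernel has square zero is a square-zero extension. So is each stage of a Postnikov tower.
\item If $M\to X\to T$ is an exact triangle of connective $D$-modules, then $D\ltimes X\to D\ltimes T$ is the square-zero extension by $M$ whose class is induced by $T\to M[1]$.
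\end{enumerate}

The next lemma lets us prescribe an extension on an open set without disturbing the fibre at the origin.

\begin{lemma}\label{lemma: denominators}
Let $W\subset U$ be a principal open set and let $M$ be perfect over $\OO$. Suppose that $\theta_0\in\Ex(D;M)$ vanishes over $W$, and let $\theta\in\Ex(D_W;M_W)$. There is a square-zero extension $D'\to D$ by $M$ such that $D'_W\simeq (D_W)^\theta$ over $D_W$, and $D'_0\simeq (D^{\theta_0})_0$ over $D_0$.
\end{lemma}
\begin{proof}
Write $W=\{x\ne0\}$, so that $x$ vanishes at the origin. For some $a$, the class $x^a\theta$ is the restriction of a global class $\theta'$. Use the class $\theta_0+x\theta'$.
\end{proof}

\subsection{Perfect complexes}
The \emph{total Betti number} of a perfect complex $P$ at a point with residue field $\kappa$ is $\dim_\kappa\HH_*(P\otimes\kappa)$.

\begin{lemma}\label{lemma: forster}
Let $P$ be a perfect $\OO_W$-complex with amplitude in $[0,m]$, where $m\ge1$. Suppose that its total Betti number is at most $\beta$ at every point of $W$. Then $P$ is equivalent to a complex of free modules in degrees $0,\dots,m$, whose total rank is bounded in terms of $\beta$, $m$ and $n$.
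\end{lemma}
\begin{proof}
Forster's theorem~\cite{forster} says that a finitely generated module over a noetherian ring of dimension $n$ which is locally generated by $\beta$ elements is generated by $\beta+n$ elements. So there is a map $\OO_W^{\beta+n}\to P$ that is surjective on $\HH_0$. Its fibre has amplitude in $[0,m-1]$ and total Betti numbers at most $2\beta+n$. Repeating this, we obtain a complex of bounded rank whose terms are free, except that the term in degree $m$ is only projective.

That term is stably free, because $K_0(\OO_W)=\mathbb Z$. A stably free module of rank greater than $n$ is free, by Bass's cancellation theorem~\cite{bass}. It therefore suffices to add the identity map of $\OO_W^{n+1}$ in degrees $m$ and $m-1$.
\end{proof}

\section{Towers of square-zero extensions}\label{section: towers}

In this section the base ring is $\OO$ or some $\OO_W$. We denote it by $\OO$ in either case. For $r\ge1$, let
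\[
Q_r=\OO[z_1,\dots,z_r]/(z_1^r,\dots,z_r^r).
\]
This is a flat complete intersection over $\OO$, and $Q_1=\OO$.

\begin{definition}
A \emph{tower of height $m$} is a finite composite of square-zero extensions by modules $\OO[j]$ with $0\le j\le m$. The number of extensions is its \emph{length}. A \emph{resolution of $D$ of height $m$ and size $B$} is a tower $Q_r\to D$ of height $m$ and length at most $B$, with $r\le B$.
\end{definition}

Both height and size are upper bounds. The pullback of a tower is a tower of the same height and length.

\begin{lemma}\label{lemma: resolution}
There is a function $\phi$, independent of the base ring, with the following property. Suppose that $D$ has a resolution of height $m\ge0$ and size $B$, and that $D'\to D$ is a tower of height $m+1$ and length at most $B$. Then $D'$ has a resolution of height $m$ and size $\phi(B)$.
\end{lemma}
\begin{proof}
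By induction it is enough to treat a single extension by $\OO[j]$. Let $Q_r\to D$ be the given resolution, and put $V=Q_r\times_DD'$. Then $V\to D'$ is a tower of height $m$, and $V$ is a square-zero extension of $Q_r$ by $\OO[j]$. It remains to resolve $V$.

Suppose that $j\ge1$. The cotangent complex of $Q_r$ is a complex of free modules in degrees $0$ and $1$, so $\Ex(Q_r;\OO[j])=0$ and $V\simeq Q_r\ltimes\OO[j]$. The section $Q_r\to V$ is a square-zero extension by $\OO[j-1]$, and $j-1\le m$.

Suppose that $j=0$. Then there are $a_i\in\OO$ such that
\[
V=\OO[z_1,\dots,z_r,e]/(z_i^r-a_ie,\ z_ie,\ e^2).
\]
Sending $z_{r+1}$ to $e$ defines a surjection $Q_{r+1}\to V$. Call a monomial exceptional if it is $z_{r+1}$, or $z_i^r$ with $i\le r$, or a monomial in $z_1,\dots,z_r$ with all exponents less than $r$. The other monomials of $Q_{r+1}$ span an ideal $J$. The kernel of $Q_{r+1}\to V$ is the direct sum of $J$ and the free module on the elements $z_i^r-a_iz_{r+1}$. Every variable multiplies these elements into $J$. Hence the kernel has a filtration by ideals with successive quotients $\OO$. So $Q_{r+1}\to V$ is a tower of height $0$ and length at most $(r+1)^{r+1}$.
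\end{proof}

We may assume that $\phi(B)\ge B$. Taking $D=Q_r$, we see that the source of a tower of height $m\ge1$ over $Q_r$ has a resolution of height $m-1$. Its size is bounded in terms of $r$ and the length of the tower.

\section{From elliptic algebras to split modules}\label{section: splitting}

The elliptic algebra $C$ is defined over a finitely generated subfield $k\subset\CC$. In this section we work over that field. Put $\Lambda=\Lambda(e_1,\dots,e_b)$ and $F=\Lambda\otimes C$. The homology of $F$ lies in degrees $0,\dots,n$, where $n=h+b$.

We say that a module over an augmented algebra is \emph{split} if it is a direct sum of shifts of the base ring. The next lemma is the only place where we use the finiteness of the minimal model of $C$, apart from the choice of $k$.

\begin{lemma}\label{lemma: split}
For all sufficiently large $b$ there is a finite sequence of square-zero extensions
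\[
A_s\to\cdots\to A_1\to F,
\]
each of them by the module $F$, such that $F$ is split as an $A_s$-module.
\end{lemma}
\begin{proof}
We first treat $C$, by truncating its de Rham complex. Let $\partial$ be the differential of $C=k[Y]$. Let $\Omega=k[Y,\delta Y]$ be the free algebra with differential $y\mapsto\delta y$. It is equivalent to $k$. The surjection $\Omega\to C$ that is the identity on $Y$ has as kernel the ideal $J$ generated by the elements $\bar y=\delta y-\partial y$. Together with $Y$, these elements freely generate $\Omega$. Therefore $J^i/J^{i+1}$ is a semifree $C$-module on finitely many generators. It follows that $\Omega/J^{h+1}\to C$ is a finite composite of square-zero extensions by modules $C[j]$, with $j\ge0$. Take $b$ to be at least as large as all these $j$.

Each $\bar y$ has positive degree, so $J^{h+1}$ vanishes in degrees $\le h$. Hence $\tau_{\le h}(\Omega/J^{h+1})\simeq k$. Since $C$ has no homology above degree $h$, the map $\Omega/J^{h+1}\to C$ factors through $k$. Thus $C$ is split over $\Omega/J^{h+1}$.

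Next we treat $\Lambda$. Let
\[
\Lambda'=\Lambda\otimes k[\xi_1,\dots,\xi_b]/(\xi_1^2,\dots,\xi_b^2),
\]
where $|\xi_i|=0$ and the differential sends $e_i$ to $\xi_i$. A complete flag of ideals in the second factor exhibits $\Lambda'\to\Lambda$ as a composite of square-zero extensions by $\Lambda$. This map factors through $\Lambda'/(\xi_1e_1,\dots,\xi_be_b)$, which is equivalent to $k$. So $\Lambda'\otimes C\to F$ is a composite of square-zero extensions by $F$, and as a module over $\Lambda'\otimes C$ we have
\begin{equation}\label{equation: split}
F\simeq\bigoplus_{j=0}^b C[j]^{\oplus\binom bj}.
\end{equation}

Now start from $\Lambda'\otimes C$, and pull back the extensions that make up $\Omega/J^{h+1}\to C$, one at a time. Regard each class with values in $C[j]$ as a class with values in $F$, by means of~\eqref{equation: split}. Projection to that summand maps the new algebra to the next stage of $\Omega/J^{h+1}\to C$, so the process can be continued. At the end we have an algebra that maps to $\Omega/J^{h+1}$ over $C$. Over this algebra $C$ is split, and by~\eqref{equation: split} so is $F$.
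\end{proof}

From now on, fix $b>h$ to which the lemma applies.

\begin{proposition}\label{proposition: root}
There is an $\OO$-algebra $E$ with a map $E\to\OO\otimes F$ such that:
\begin{enumerate}
\item $E_0\simeq F\ltimes F^a$ over $F$, for some $a$.
\item $E$ has a resolution $Q\to E$ of height $n-1$.
\item After any extension of $k$, and for any non-zero linear form $\ell$, the $E$-module $\OO\otimes F$ becomes split when $\ell$ is inverted.
\end{enumerate}
\end{proposition}
\begin{proof}
Start with $E=\OO\otimes F$. For $i=1,\dots,n$ in turn, pull back the extensions of Lemma~\ref{lemma: split} over the set $\{t_i\ne0\}$, one at a time. Extend each of them over $\mathbb A^n$ by Lemma~\ref{lemma: denominators}, with $\theta_0=0$. All these extensions are trivial at the origin, which gives (1).

The Postnikov filtrations of $F$, as an algebra and as a module, show that $E\to\OO$ is a tower of height $n$. So (2) follows from Lemma~\ref{lemma: resolution}.

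By construction $E[1/t_i]$ acts on $\OO[1/t_i]\otimes F$ through $\OO[1/t_i]\otimes A_s$, so this module is split. Therefore, for every $j$, the map
\[
\Hom_E(\OO[j],\OO\otimes F)\to\OO\otimes\HH_j(F)
\]
becomes surjective after inverting any $t_i$. Its cokernel is supported at the origin, so it also becomes surjective after inverting $\ell$. Lifting a basis of $\HH_*(F)$ proves (3).
\end{proof}

\section{Cells and their errors}\label{section: cells}

In the next two lemmas the ground field is any extension of $k$, and $\ell$ is a non-zero linear form.

\begin{lemma}\label{lemma: cell}
For every $0\le j\le n$ there are $\varepsilon\in\{0,1\}$ and an exact triangle of $E$-modules
\begin{equation}\label{equation: cell}
\OO[j]\oplus\OO[\varepsilon]\to X\to T
\end{equation}
such that $X_0\simeq F$ as an $E_0$-module, $T$ is perfect over $\OO$ with amplitude in $[0,n+1]$, and $T[1/\ell]\simeq0$.
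\end{lemma}
\begin{proof}
Consider $E$-modules $X$ that are perfect over $\OO$ with amplitude in $[0,n]$, satisfy $X_0\simeq F$, and become split when $\ell$ is inverted. One example is $\OO\otimes F$.

We claim that two summands $\OO[i]$ and $\OO[i+1]$ of $X[1/\ell]$ can always be cancelled. Choose a map $\OO[i]\to X$ which, after inverting $\ell$, is a unit multiple of the inclusion of the first summand. Let $X'$ be its cone. Then $X$ is the fibre of a map $\gamma\colon X'\to\OO[i+1]$ that vanishes after inverting $\ell$. Choose $\pi\colon X'\to\OO[i+1]$ which, after inverting $\ell$, is a unit multiple of the projection to the second summand. The fibre of $\gamma+\ell\pi$ is again a module of the kind considered, and it has lost exactly these two summands.

Let $c(q)$ be the Poincar\'e polynomial of $C$. That of $F$ is $(1+q)^bc(q)$. Since $b>h$, the polynomial $(1+q)^{b-1}c(q)$ has a positive coefficient in each degree $0,\dots,n-1$. So the summands of $(\OO\otimes F)[1/\ell]$ can be grouped into pairs of adjacent degrees, in such a way that every pair of degrees $(i,i+1)$ with $0\le i<n$ occurs.

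For $j\ge1$, choose $\varepsilon$ so that $j-\varepsilon$ is odd. Keep one pair in each of the degrees $(\varepsilon,\varepsilon+1),(\varepsilon+2,\varepsilon+3),\dots,(j-1,j)$, and cancel the other pairs. Then cancel the summands in degrees $\varepsilon+1,\dots,j-1$ against each other. For $j=0$, put $\varepsilon=1$ and keep just one pair in degrees $(0,1)$. In either case only summands in degrees $j$ and $\varepsilon$ remain. Clearing denominators gives the first map of~\eqref{equation: cell}, and we let $T$ be its cone.
\end{proof}

We call the summand $\OO[j]$ in~\eqref{equation: cell} a \emph{cell of degree $j$}. We call $\OO[\varepsilon]$ its \emph{companion}, and $T$ its \emph{error}. Recall the resolution $Q\to E$ from Proposition~\ref{proposition: root}.

\begin{lemma}\label{lemma: filtration}
As a $Q$-module, $T$ is a finite iterated extension of perfect $\OO$-complexes that have amplitude in $[0,n+1]$ and are supported on the hyperplane $\ell=0$.
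\end{lemma}
\begin{proof}
We prove this for every $Q$-module $T$ that is perfect over $\OO$, is supported on $\ell=0$, and has amplitude in $[0,m]$ with $m\le n+1$. We use induction on $m$.

If $m\le1$, then $\HH_1(T)$ is both torsion and torsion-free, so $T$ is discrete. Filter it by the powers of the augmentation ideal of $Q$. The layers are finitely generated $\OO$-modules, and have projective dimension at most $n$.

Let $m\ge2$, and write $(-)^\vee$ for the derived dual over $\OO$. The module $\HH_{-m}(T^\vee)$ is finitely generated and is killed by some $\ell^v$. So there is a map $(Q/\ell^v)^u[-m]\to T^\vee$ that is surjective on $\HH_{-m}$. Since $Q^\vee\cong Q$, its dual is a map
\[
T\to(Q/\ell^v)^u[m-1].
\]
The fibre of this map is connective, and its dual has no homology in degrees $\le -m$. So the fibre has amplitude in $[0,m-1]$, and the inductive hypothesis applies to it. The target is an iterated extension of copies of $(\OO/\ell^v)[m-1]$, which has amplitude in $[m-1,m]$.
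\end{proof}

We need these constructions to be uniform in $\ell$. So we carry them out once, for each $j$, for the generic form $\sum\lambda_it_i$ over the field $k(\lambda_1,\dots,\lambda_n)$. Let $\beta$ bound both the number of layers in Lemma~\ref{lemma: filtration} and the total rank of a finite projective complex representing each layer.

Now extend scalars to $\CC$. Choose linear forms $\ell_1,\ell_2,\dots$ whose coefficients are jointly algebraically independent over $k$. Any $n$ of these forms are linearly independent. Each $\ell_c$ is the image of the generic form under an embedding $k(\lambda_1,\dots,\lambda_n)\to\CC$ over $k$. Base change along this embedding gives a cell of any desired degree for $\ell_c$, with the same bound $\beta$. We denote its triangle by
\[
\OO[j_c]\oplus\OO[\varepsilon_c]\to X_c\to T_c.
\]

\begin{proposition}\label{proposition: uniform}
There is a number $B_0$ with the following property. For every finite set of indices $c$, every choice of the degrees $j_c$, and every principal open set $W\subset U$, the algebra $E\ltimes\bigoplus_cT_c$ has a resolution of height $n$ and size $B_0$ over $W$.
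\end{proposition}
\begin{proof}
Let $T=\bigoplus_cT_c$. Taking the direct sum of the filtrations of the $T_c$, we filter the $Q$-module $T$ with at most $\beta$ layers. A point of $U$ lies on at most $n-1$ of the hyperplanes $\ell_c=0$. So each layer has total Betti number at most $(n-1)\beta$ at every point of $W$.

By Lemma~\ref{lemma: forster}, $T_W$ is an iterated extension of a bounded number of modules $\OO_W[j]$ with $0\le j\le n+1$. Thus, over $W$, the map $Q\ltimes T\to Q$ is a tower of height $n+1$ and bounded length. By Lemma~\ref{lemma: resolution}, $(Q\ltimes T)_W$ has a resolution of height $n$ and bounded size. Compose it with $Q\ltimes T\to E\ltimes T$, which is a pullback of the fixed tower $Q\to E$.
\end{proof}

\section{Proof of the main theorem}\label{section: proof}

For a finite set of cells, put
\[
D^{\mathrm{err}}=E\ltimes\bigoplus_cT_c.
\]
The algebra $E\ltimes\bigoplus_cX_c$ is a square-zero extension of $D^{\mathrm{err}}$ by the sum of all the cells and companions. Each cell or companion $\OO[j]$ thus comes with a class in $\Ex(D^{\mathrm{err}};\OO[j])$, which we call its \emph{original class}. This class vanishes off the hyperplane $\ell_c=0$, because $T_c$ does.

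Suppose that $D\to D^{\mathrm{err}}$ is a tower. To \emph{attach} a cell or companion to $D$ means to form a square-zero extension of $D$ by it, whose class agrees at the origin with the pullback of the original class. We will use two observations.
\begin{enumerate}
\item[(a)] If $W$ misses the hyperplane $\ell_c=0$, then by Lemma~\ref{lemma: denominators} we may prescribe the extension over $W$ arbitrarily.
\item[(b)] If every cell and every companion is attached exactly once, in any order, then the fibre at the origin of the resulting algebra is
\[
\Bigl(E\ltimes\bigoplus_cX_c\Bigr)_0\simeq F\ltimes F^N=S\otimes F.
\]
Here $S=\CC\ltimes\CC^N$, and $N$ is $a$ plus the number of cells.
\end{enumerate}

\begin{proposition}\label{proposition: flat}
There is a finite set of cells that can be attached to $D^{\mathrm{err}}$, each exactly once, so that the resulting algebra is, locally on $U$, a tower of height $0$ over $\OO$.
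\end{proposition}
\begin{proof}
We describe a procedure, and check at the end that the cells it needs can be chosen in advance. There are $n+1$ rounds, labelled $m=n,n-1,\dots,0$. At the start of round $m$ we have a tower $D\to D^{\mathrm{err}}$, a number $B$, and a cover of $U$ by principal open sets $W_1,\dots,W_p$ such that
\begin{equation}\label{equation: invariant}
\text{$D$ has a resolution of height $m$ and size $B$ over each $W_i$.}
\end{equation}
For the first round take $D=D^{\mathrm{err}}$, $B=B_0$ and $W_i=\{t_i\ne0\}$, and apply Proposition~\ref{proposition: uniform}.

Round $m$ has one step for each pair $(i,\nu)$ with $1\le i\le p$ and $1\le\nu\le n$. In this step we take a packet of unused cells, containing exactly $B$ cells of each degree $0,\dots,m$. Let $W_{i\nu}$ be the complement in $W_i$ of their hyperplanes. By~\eqref{equation: invariant} and (a), we can attach some of these cells so that the algebra becomes $Q_r$ over $W_{i\nu}$, with $r\le B$. Attach the rest of the packet using the original classes. Altogether we have added a tower of height $m$ and length $(m+1)B$. By Lemma~\ref{lemma: resolution}, condition~\eqref{equation: invariant} holds for the new algebra once $B$ is replaced with $\phi((m+1)B)$. We then go on to the next step.

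The sets $W_{i1},\dots,W_{in}$ cover $W_i$. Indeed, a point of $W_i$ outside all of them would lie on $n$ different hyperplanes $\ell_c=0$, and these meet only at the origin. At the end of the round, the restriction of our algebra to each $W_{i\nu}$ is a tower of height $m$ over some $Q_r$. Both $r$ and the length of this tower are at most the number of cells used in the round. If $m\ge1$, then Lemma~\ref{lemma: resolution} gives~\eqref{equation: invariant} for round $m-1$, with the cover $\{W_{i\nu}\}$ and with $B$ equal to $\phi$ of that number. If $m=0$ we are done, since $Q_r\to\OO$ is a tower of height $0$.

The number of steps and the successive values of $B$ depend only on $n$, $B_0$ and $\phi$. Hence so does the number of cells of each degree that the procedure uses. Since $B_0$ does not depend on the set of cells, we may choose exactly that many cells at the outset.
\end{proof}

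Now we attach the companions. First attach those of degree $0$, using their original classes. The result is an algebra $V$ that is still, locally on $U$, a tower of height $0$ over $\OO$. In particular it is a vector bundle on $U$, of some rank $\rho$.

By (b), attaching the companions of degree $1$ produces a perfect complex with fibre $S\otimes F$. This has Euler characteristic zero, because of the factor $\Lambda$. So there are exactly $\rho$ companions of degree $1$. Choose a non-empty principal open set $W$ that misses all the hyperplanes, and over which $V\to\OO$ is a tower of height $0$. As a module over itself, $V_W$ is an iterated extension of $\rho$ copies of $\OO_W$. By (a), we can attach the remaining companions so as to obtain an algebra $D$ with
\[
D_W\simeq V_W\ltimes V_W[1],\qquad D_0\simeq S\otimes F.
\]

Over $U$ the algebra $D$ has amplitude in $[0,1]$. So over $U$ the module $\HH_1(D)$ is torsion-free, and the higher homology vanishes. The same holds at the origin. To see this, let $\HH_j(D)$ be the top non-zero homology, so that $j\ge1$. Its submodule killed by $(t_1,\dots,t_n)$ is $\HH_{j+n}(D_0)$, which is zero since $F$ has no homology above degree $n$. Hence $j=1$ and $\HH_1(D)$ is torsion-free.

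The last homology group is removed by deforming the differential. In this step we give up the augmentation.

\begin{lemma}\label{lemma: cut}
Let $\kappa$ be the fraction field of $\OO$. Suppose that $\HH_i(D)=0$ for $i\ge2$, that $\HH_1(D)$ is torsion-free over $\OO$, and that $D\otimes\kappa\simeq A\ltimes A[1]$ for a discrete $\kappa$-algebra $A$. Then there is a finitely generated discrete $\OO$-algebra $R$ with $R_0\simeq D_0$.
\end{lemma}
\begin{proof}
Truncating a semifree model, we represent $D$ by a two-term differential graded algebra $\partial\colon M\to G$. Here $G$ is a polynomial ring over $\OO$ in finitely many variables, and $M$ is a finitely generated $G$-module. The Leibniz rule says that
\begin{equation}\label{equation: leibniz}
\partial(x)y=\partial(y)x\qquad\text{for all }x,y\in M.
\end{equation}

A map out of a polynomial ring is determined up to homotopy by its effect on $\HH_0$. Therefore $G\otimes\kappa\to A\ltimes A[1]$ factors through $A$, and $D\otimes\kappa$ is equivalent to $A\oplus A[1]$ as a $G\otimes\kappa$-module. This means that $\HH_1(D)\otimes\kappa$ is a direct summand of $M\otimes\kappa$. Let $M'\subset M$ be the preimage of a complement. Since $\HH_1(D)$ is torsion-free, $\partial$ is injective on $M'$. By~\eqref{equation: leibniz}, $M'\to\partial M'$ is an acyclic differential graded ideal. Divide by it, and keep the notation $M\to G$ for the quotient.

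Now $M$ is torsion-free over $\OO$, the map $\partial\otimes\kappa$ is zero, and $M\otimes\kappa$ is free of rank one over $G\otimes\kappa=A$. Choose a $G$-linear map $\iota\colon M\to G$ that becomes an isomorphism over $\kappa$. It satisfies~\eqref{equation: leibniz} over $\kappa$, and hence over $\OO$, because $M$ is torsion-free. So
\[
\partial+s\iota\colon M[s]\to G[s]
\]
is a differential graded algebra over $\OO[s]$. Its derived specializations at $s=0$ and at $s=t_1$ are the ordinary ones, and they have the same fibre at $t_1=\dots=t_n=0$. The first is $D$. In the second, the differential $\partial+t_1\iota$ is an isomorphism over $\kappa$, so it is injective. Let $R$ be its cokernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: main}]
Apply Lemma~\ref{lemma: cut} to the algebra $D$ constructed above. The fibre $R_0$ is the Koszul complex $K=K(t_1,\dots,t_n;R)$, and it is equivalent to $S\otimes F$. In particular $R/(t_1,\dots,t_n)\cong S$. Localize $R$ at the unique maximal ideal that contains the $t_i$. This does not change the homology of $K$, and proves~\eqref{equation: main}.

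The maps $R\to K\to S$ give an exact triangle
\begin{equation}\label{equation: triangle}
S^n[1]\to L_{S/R}\to L_{S/K},\qquad L_{S/K}\simeq S\otimes(L_{F/\CC}\otimes_F\CC)[1].
\end{equation}
Since $\Lambda\otimes\CC[Y]$ is a minimal model of $F$, we have $L_{F/\CC}\otimes_F\CC\simeq\CC^b[1]\oplus Y$. Formula~\eqref{equation: AQ} follows from the long exact sequence.
\end{proof}

\section{Application: Betti numbers}\label{section: betti}

A tensor product of elliptic algebras is elliptic, and its space of generators is the direct sum of those of the factors. This is all that we need in order to prescribe Betti numbers.

\begin{proof}[Proof of Corollary~\ref{corollary: betti}]
For even $i\ge4$, let $C_i$ be the exterior algebra on one generator of degree $i-1$. It contributes to~\eqref{equation: AQ} in degree $i$ only.

For odd $i$ with $3\le i\le m$, let $C_i=\CC[z]/(z^r)$, where $|z|=i-1$ and $r\ge2$ is the least integer with $r(i-1)+2>m$. Its minimal model has generators in degrees $i-1$ and $r(i-1)+1$. So it contributes in degrees $i$ and $r(i-1)+2$. By the choice of $r$,
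\[
m<r(i-1)+2\le\max(2i,\,m+i-1)\le2m.
\]
Apply Theorem~\ref{theorem: main} to $\bigotimes_{i=3}^mC_i^{\otimes\beta_i}$.
\end{proof}

\section{Application: orbit spaces}\label{section: orbits}

We return to the spaces $Z(l,d)$. In this section $k$ is any field, and derived rings are simplicial commutative rings. In characteristic zero these are equivalent to the algebras used so far. The result of Arone and Brantner~\cite{AB} that we need is the following formula for the trivial square-zero extension $C=k\oplus k[l]$:
\begin{equation}\label{equation: AB}
\begin{split}
\HH_i(L_{C/k}\otimes_Ck)&\cong\bigoplus_{d\ge1}\widetilde\HH_i\bigl(\Sigma|\Pi_d|^\diamond\wedge_{\Sigma_d}S^{ld};k\bigr)\\
&\cong\bigoplus_{d\ge1}\widetilde\HH_{i-2}(Z(l,d);k).
\end{split}
\end{equation}

\begin{proof}[Proof of Corollary~\ref{corollary: orbits}]
The algebra $\CC\oplus\CC[l]$ is elliptic. So for $k=\CC$ the assertion follows from Theorem~\ref{theorem: main} and~\eqref{equation: AB}.

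Let $R$ be the finitely generated $\CC[t_1,\dots,t_n]$-algebra obtained from Lemma~\ref{lemma: cut}, before localization. It has a flat model $R_A$ over a finitely generated subring $A\subset\CC$. Consider the two simplicial commutative $A$-algebras
\[
K(t_1,\dots,t_n;R_A),\qquad
(A\oplus A^N)\otimes(A\otimes_{A[x_1,\dots,x_b]}A)\otimes(A\oplus A[l]).
\]
They become equivalent over $\CC$. Both are $n$-truncated and almost of finite presentation, so they are compact objects among $n$-truncated $A$-algebras. By generic freeness we may assume that their homotopy groups are free over $A$, so that they remain $n$-truncated after any base change. Now $\CC$ is the filtered union of its finitely generated $A$-subalgebras. Hence, after enlarging $A$, the equivalence is defined over $A$.

For all but finitely many $p$ there is a homomorphism $A\to k=\overline{\mathbb F}_p$. Base change along it, followed by localization, gives~\eqref{equation: main} over $k$. The triangle~\eqref{equation: triangle} is valid over $k$ as well, and the factor $k\otimes_{k[x_1,\dots,x_b]}k$ again contributes to $L_{S/K}$ only in degree two. So for $i\ge3$ we have
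\[
\AQ_i(S|R;k)\cong\HH_{i-1}(L_{C/k}\otimes_Ck),
\]
and~\eqref{equation: AB} completes the proof.
\end{proof}

\end{document}
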